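\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,fullpage,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{Conj}{Conjecture}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{theorem}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\M}{\mathfrak{M}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\edim}{edim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}

\title{Linear roots of forms and the Lech--Hironaka conjecture}
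\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lech and Hironaka asked whether the Hilbert--Samuel function can decrease under a flat local extension $(R,\m)\to(S,\n)$. The inequality between the leading coefficients was established recently, but the question about the functions themselves is open. We prove that $\ell(\m^n/\m^{n+1})\le \ell(\n^n/\n^{n+1})$ for every $n$ when $S$ is the local ring at the vertex of a standard graded algebra in characteristic zero. Nothing is assumed about $R$, the map, or the closed fiber. We prove the same inequality in every characteristic when the tangent cone of the closed fiber is defined by quadrics and the residue field extension is separable.

There are two steps. First, in characteristic zero, flatness forces $\m S$ to be homogeneous once power series variables have been split off from $R$. Second, roots of forms by matrices of linear forms give a factorization of the Hilbert series of the closed fiber. The first step also shows that quasi-homogeneous and toric singularities descend along flat local maps.
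\end{abstract}

\maketitle

\section{Introduction}

For a Noetherian local ring $(R,\m)$, put $H_R(n)=\ell(\m^n/\m^{n+1})$. In 1964 Lech \cite{Lech64} asked whether some iterated sum of $H_R$ is bounded by the corresponding sum of $H_S$ whenever $S$ is flat over $R$. Hironaka \cite{Hironaka} asked whether one summation is enough.

\begin{Conj}[Lech--Hironaka]
Let $(R,\m)\to(S,\n)$ be a flat local extension of Noetherian local rings of the same dimension. Then $\ell(R/\m^n)\le\ell(S/\n^n)$ for all $n$.
\end{Conj}

Larfeldt and Lech \cite{LL} showed that this problem is equivalent to a localization problem for Hilbert functions of arbitrary Noetherian rings. Letting $n\to\infty$ gives Lech's multiplicity conjecture $e(R)\le e(S)$ \cite{Lech60}. Ma \cite{Ma} proved that inequality when $R$ is standard graded over a perfect field. Meng \cite{Meng} proved it when $S$ is standard graded and $\m S$ is homogeneous, and a proof in general appears in \cite{OpenAI}.

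These results are asymptotic and do not compare the two functions in a given degree. Lech proved $H_R(1)\le H_S(1)$. Beyond this, the classical results in all degrees concern a regular base or special closed fibers: complete intersections \cite{Lech64}, fibers with restricted deformation theory \cite{Herzog,Jahnel}, and fibers whose tangent cone is defined by monomials of degree two \cite{Richter}.

Our main result proves the conjecture for all standard graded targets in characteristic zero. No summation is needed.

\begin{ThmA}[=Theorem \ref{thm:main}]
Let $(R,\m)\to(S,\n)$ be a flat local extension of Noetherian local rings. Suppose that $\widehat S$ is the completion of a standard graded algebra over a field of characteristic zero. Then $H_R(n)\le H_S(n)$ for all $n$.
\end{ThmA}

In Theorem A the ring $R$ and the closed fiber are arbitrary, and the map need not respect the grading or the ground field. The proof gives more. For instance, if $\dim R=\dim S$, then
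\[
H_S(n)\ \ge\ H_R(n)+(\edim S-\edim R)\,H_R(n-1)\qquad(n\ge1).
\]

The first ingredient concerns sequences that are \emph{independent} in the sense of Lech. Minimal generators of $\m S$ always form such a sequence. If $f_1,\dots,f_r$ are independent forms of degrees $w_1,\dots,w_r$ in a standard graded ring $A$, we show that the Hilbert series of $A/(f_1,\dots,f_r)$ is the product of $\prod_i(1+z+\dots+z^{w_i-1})$ and a series with nonnegative coefficients (Theorem \ref{thm:factor}). To see this we write $f_i$ as the $w_i$-th power of a matrix of linear forms, as in the construction of Ulrich modules over strict complete intersections \cite{BH,HUB}. These factors make up for the fact that elements of $\m$ can have high order in $S$. The factorization also applies to nongraded targets.

\begin{ThmB}[see Corollary \ref{cor:quadrics}]
Let $(R,\m)\to(S,\n)$ be a flat local extension of Noetherian local rings with separable residue field extension. If the tangent cone of $S/\m S$ is defined by quadrics, then $H_R(n)\le H_S(n)$ for all $n$.
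\end{ThmB}

Theorem B holds in mixed characteristic and covers all closed fibers with Koszul tangent cone. Richter \cite{Richter} treated monomial quadrics in $v$ variables over a field, after $v+1$ summations.

The second ingredient is a rigidity property of flat maps. In characteristic zero, if $R$ is complete and is not a power series ring over a subring, then \emph{every} derivation of $S$ preserves $\m S$. Applied to the Euler derivation, this shows that the homogeneity assumed in \cite{Meng} can always be arranged. It also shows that gradings descend.

\begin{ThmC}[see Theorem \ref{thm:descent}]
Let $k$ be an algebraically closed field of characteristic zero, and let $R\to S$ be a flat local homomorphism of complete local $k$-algebras with residue field $k$. If $S$ is the completion of a positively graded $k$-algebra, then so is $R$. If $S$ is a normal toric singularity, then so is $R$.
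\end{ThmC}

\subsection*{What remains open}
We do not settle the Lech--Hironaka conjecture for arbitrary targets. For graded targets in positive characteristic we prove it only under one of two extra hypotheses, stated in Theorem \ref{thm:main}. When the closed fiber has dimension $d>0$, one also expects the inequality with $R[[u_1,\dots,u_d]]$ in place of $R$. For graded targets we obtain this with the depth of the fiber in place of $d$, and hence in full when the fiber is Cohen--Macaulay.

\subsection*{Notations and Conventions}
Rings are commutative and Noetherian. We write $h_R=\sum_n H_R(n)z^n$ for a local ring $R$, and $h_X$ for the Hilbert series of a graded module $X$. The symbol $\succeq$ denotes coefficientwise inequality of power series. We set $[w]=1+z+\dots+z^{w-1}$. A graded algebra $A$ is always completed at its homogeneous maximal ideal $A_+$. Derivations are not assumed linear over a subfield unless we say so.

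\section{Independent sequences and strict extensions}

This section contains the factorization of Hilbert series and its application to Theorem B. We need Lech's notion of independence for modules as well as rings.

\begin{definition}
Let $X$ be a module over a ring $\Lambda$. Elements $x_1,\dots,x_r\in\Lambda$ are \emph{independent on $X$} if in every relation $\sum x_im_i=0$ with $m_i\in X$, each $m_i$ lies in $(x_1,\dots,x_r)X$.
\end{definition}

If $\q=(x_1,\dots,x_r)$ and the classes of the $x_i$ form a basis of $\q/\q^2$ over $\Lambda/\q$, then the $x_i$ are independent on every free $\Lambda$-module. The next lemma is due to Lech \cite{Lech64} when $X=\Lambda$, and his proof carries over.

\begin{lemma}\label{lem:lech}
Write $x'=x_2,\dots,x_r$, and suppose that $ab,x'$ is independent on $X$. Then so are $a,x'$ and $b,x'$, and the sequence
\[
0\to X/(b,x')X\xrightarrow{\ a\ }X/(ab,x')X\to X/(a,x')X\to0
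\]
is exact.
\end{lemma}

\begin{proof}
Suppose that $am_1+\sum_{i\ge2}x_im_i=0$. Multiplying by $b$ and using independence, we get
\begin{equation}\label{eq:first}
m_1=abn_1+\sum_{i\ge2}x_in_i\quad\text{for some }n_i\in X.
\end{equation}
Substitution gives $ab(an_1)+\sum_{i\ge2}x_i(m_i+an_i)=0$. Hence $m_i+an_i\in(ab,x')X$ for $i\ge2$, and so all $m_i$ lie in $(a,x')X$. Thus $a,x'$ is independent. The same holds for $b,x'$ by symmetry.

For exactness, only injectivity needs proof. If $am=abn+\sum_{i\ge2}x_in_i$, then \eqref{eq:first}, applied to $m_1=m-bn$, gives $m\in(b,x')X$.
\end{proof}

The following lemma goes back to Backelin and Herzog \cite{BH}; see also \cite{HUB}. We recall a proof that works in every characteristic.

\begin{lemma}\label{lem:root}
Let $A$ be standard graded over an algebraically closed field $K$, and let $f\in A_w$ with $w\ge1$. There is a square matrix $\Theta$ of positive size, with entries in $A_1$, such that $\Theta^w=f\cdot\mathrm{id}$.
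\end{lemma}

\begin{proof}
If $f$ is a product of linear forms $l_j$, $j\in\mathbb Z/w$, define $\Theta e_j=l_je_{j+1}$. Every $f$ is a sum of such products. It therefore suffices to construct a root of $f+f'$ from roots $\Theta$ of $f$ and $\Theta'$ of $f'$.

Let $\zeta\in K$ be a root of the $w$-th cyclotomic polynomial. Define $\sigma e_j=e_{j+1}$ and $\tau e_j=\zeta^je_j$ for $j\in\mathbb Z/w$. Put
\[
U=\Theta\otimes1\otimes\sigma,\qquad V=1\otimes\Theta'\otimes\tau .
\]
Then $VU=\zeta UV$, $U^w=f$ and $V^w=f'$. For $0<j<w$, the Gaussian binomial coefficient $\binom wj_q$ is divisible in $\mathbb Z[q]$ by the $w$-th cyclotomic polynomial. The $q$-binomial theorem now gives $(U+V)^w=f+f'$.
\end{proof}

\begin{theorem}\label{thm:factor}
Let $A$ be standard graded over a field $K$. Let $f_1,\dots,f_r$ be forms of positive degrees $w_1,\dots,w_r$ that are independent on $A$. Put $\q=(f_1,\dots,f_r)$ and $t=\depth A/\q$. Then
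\[
h_{A/\q}=\frac{G}{(1-z)^t}\prod_{i=1}^r[w_i],
\]
where $G$ is a power series with nonnegative integer coefficients and constant term $1$.
\end{theorem}

\begin{proof}
Independence is preserved by flat base change, so we may assume that $K$ is algebraically closed.

Let $l$ be a linear form that is regular on $A/\q$. We claim that the $f_i$ remain independent on $A/lA$. Suppose $\sum f_ia_i=lb$. Then $b\in\q$, say $b=\sum f_ib_i$. Hence $\sum f_i(a_i-lb_i)=0$, and so $a_i\in\q+lA$, as claimed. Passing to $A/lA$ multiplies $h_{A/\q}$ by $1-z$. We may therefore assume $t=0$.

By Lemma \ref{lem:root}, choose matrices $\Theta_i$ of linear forms, of size $\nu_i$, with $\Theta_i^{w_i}=f_i$. Put $\nu=\prod\nu_i$ and
\[
X=A^{\nu_1}\otimes_A\dots\otimes_AA^{\nu_r}=A^\nu .
\]
Let $\theta_i$ act by $\Theta_i$ on the $i$-th factor. These operators commute, so $X$ is a graded module over $K[\theta_1,\dots,\theta_r]$ with $\deg\theta_i=1$. Since $\theta_i^{w_i}$ acts as $f_i$, the sequence $\theta_1^{w_1},\dots,\theta_r^{w_r}$ is independent on $X$.

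By Lemma \ref{lem:lech}, the sequence $\theta_1^{a_1},\dots,\theta_r^{a_r}$ is independent whenever $1\le a_i\le w_i$. Let $h(a_1,\dots,a_r)$ be the Hilbert series of the quotient of $X$ by this sequence. For $a_1\ge2$, the exact sequence of Lemma \ref{lem:lech} gives
\[
h(a_1,a_2,\dots,a_r)=h(1,a_2,\dots,a_r)+z\,h(a_1-1,a_2,\dots,a_r).
\]
The same holds in each of the other arguments. It follows that
\[
\nu\,h_{A/\q}=h(w_1,\dots,w_r)=h(1,\dots,1)\prod_i[w_i].
\]
Thus $G=h(1,\dots,1)/\nu$ has nonnegative coefficients. Each $[w_i]$ is a unit of $\mathbb Z[[z]]$ with constant term $1$, so $G\in\mathbb Z[[z]]$ and $G(0)=1$.
\end{proof}

\begin{remark}
When $A/\q$ has finite length, setting $z=1$ gives $\ell(A/\q)\ge\prod w_i$. Length bounds of this kind are due to Lech \cite{Lech64} and Hanes \cite{Hanes}. For Hilbert functions we need the statement in each degree.
\end{remark}

To treat nongraded rings we shall adjoin roots of elements of $R$. The next lemma controls this operation. It rests on the length formula of Singh \cite{Singh}.

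\begin{lemma}\label{lem:hypersurface}
Let $R$ be a local ring, and let $g$ lie in the maximal ideal $\M$ of $T=R[[y]]$. Then $h_{T/gT}\succeq h_R$.
\end{lemma}

\begin{proof}
Put $Z_n=(\M^{n+1}:g)/\M^n$ for $n\ge0$. The exact sequence
\[
0\to Z_n\to T/\M^n\xrightarrow{\ g\ }T/\M^{n+1}\to T/(gT+\M^{n+1})\to0
\]
gives $\ell(T/(gT+\M^{n+1}))=H_T(n)+\ell(Z_n)$. Since $H_T(n)=\sum_{j\le n}H_R(j)$, we obtain
\[
H_{T/gT}(n)=H_R(n)+\ell(Z_n)-\ell(Z_{n-1})\qquad(n\ge1).
\]
We have $\M^n:y=\M^{n-1}$, so multiplication by $y$ embeds $Z_{n-1}$ in $Z_n$.
\end{proof}

\begin{definition}
Let $(R,\m)\to(S,\n)$ be a flat local extension inducing an isomorphism of residue fields. We call it \emph{strict} if the kernel of $\gr_\n S\to\gr_\n(S/\m S)$ is generated by the $\n$-adic initial forms of elements of $R$.
\end{definition}

The initial forms may have any degrees. If they can all be taken linear, the extension is tangentially flat in the usual sense. The freeness established in the first half of the next proof is a case of B.~Herzog's tangential flatness for general filtrations \cite{Herzog}.

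\begin{theorem}\label{thm:strict}
Let $(R,\m)\to(S,\n)$ be strict, and put $t=\depth\gr_\n(S/\m S)$. Then $h_S\succeq h_R/(1-z)^t$. In particular, $H_R(n)\le H_S(n)$ for all $n$.
\end{theorem}

\begin{proof}
We may assume that $R$ and $S$ are complete. Let $k$ be their residue field, let $A=\gr_\n S$, and let $\q$ be the kernel of $A\to\gr_\n(S/\m S)$. Choose $x_1,\dots,x_r\in\m$ whose initial forms $f_1,\dots,f_r$ minimally generate $\q$, and put $w_i=\deg f_i$. Define ideals of $R$ by
\[
F^j=\bigl(x^\alpha : \textstyle\sum_i w_i\alpha_i\ge j\bigr)\qquad(j\in\mathbb Z),
\]
and let $B=\bigoplus_{j\ge0}F^j/F^{j+1}$.

We first show that $A$ is free over $B$. Choose elements $e_\mu\in S$, of orders $d_\mu$, whose initial forms $e_\mu^*$ give a $k$-basis of $A/\q$. Only finitely many $e_\mu$ have any given order, so there is an $R$-linear map
\[
\psi\colon\prod_\mu R\to S,\qquad (a_\mu)\mapsto\sum_\mu a_\mu e_\mu .
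\]
By the graded Nakayama lemma, the elements $f^\alpha e_\mu^*$ span $A$ over $k$. Successive approximation then gives
\begin{equation}\label{eq:filtration}
\psi\Bigl(\prod_\mu F^{j-d_\mu}\Bigr)=\n^j\qquad(j\ge0).
\end{equation}
In particular $\psi$ is surjective. Let $Z$ be its kernel. The map $\psi\otimes_Rk\colon\prod_\mu k\to S/\m S$ is bijective by the choice of the $e_\mu$. Since $S$ is flat over $R$, it follows that $Z=\m Z$. Hence $Z\subseteq\bigcap_n\prod_\mu\m^n=0$.

Now \eqref{eq:filtration} shows that $F^1=\m$ and that the $e_\mu^*$ form a basis of $A$ over $B$. Consequently $h_S=h_B\,h_{A/\q}$. Moreover $\q=B_+A$, so $\q/\q^2$ is free over $A/\q$. Its minimal generators $f_i$ form a basis, and hence they are independent. Theorem \ref{thm:factor} gives
\begin{equation}\label{eq:strict}
h_S\ \succeq\ \frac{h_B\prod_i[w_i]}{(1-z)^t}.
\end{equation}

Finally, put $R'=R[[y_1,\dots,y_r]]/(y_i^{w_i}-x_i : 1\le i\le r)$. It is free over $R$ on the monomials $y^\beta$ with $0\le\beta_i<w_i$. Its maximal ideal is $(y)$, because the $x_i$ generate $\m$, and
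\[
(y)^n=\bigoplus_\beta F^{n-|\beta|}y^\beta .
\]
Thus $h_{R'}=h_B\prod_i[w_i]$. Applying Lemma \ref{lem:hypersurface} $r$ times gives $h_{R'}\succeq h_R$. Together with \eqref{eq:strict}, this proves the theorem.
\end{proof}

Theorem B is the case $D=2$ of the following corollary. In that case the condition $\m S\subseteq\n^{D-1}$ holds automatically.

\begin{corollary}\label{cor:quadrics}
Let $(R,\m,k)\to(S,\n,K)$ be a flat local extension with $K/k$ separable, and let $D\ge2$. Suppose that $\m S\subseteq\n^{D-1}$ and that $\gr_\n(S/\m S)$ is defined by forms of degree at most $D$. Then $H_R(n)\le H_S(n)$ for all $n$.
\end{corollary}

\begin{proof}
We may assume that $R$ and $S$ are complete. We first reduce to $K=k$. Let $C\to R$ be a map inducing the identity of $k$, where $C$ is $k$ in residue characteristic zero and a Cohen ring of $k$ otherwise. Let $C\to C'$ be the corresponding extension with residue field $K$. It is formally smooth because $K/k$ is separable, so $C\to S$ extends to a map $C'\to S$ inducing the identity of $K$; see \cite[\S\S28--29]{Matsumura}. The ring $R'=R\,\widehat\otimes_CC'$ is flat over $R$, with maximal ideal $\m R'$ and residue field $K$. Hence $h_{R'}=h_R$. Also $\Tor_1^{R'}(K,S)=\Tor_1^R(k,S)=0$, so $S$ is flat over $R'$. We replace $R$ by $R'$.

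By Theorem \ref{thm:strict}, it remains to check that the extension is strict. The kernel of $\gr_\n S\to\gr_\n(S/\m S)$ is generated in degrees at most $D$. Let $a\in\m S$ have order $j\le D$. Since $K=k$, we can write
\[
a=x+\sum_i s_ix_i\qquad\text{with }x,x_i\in\m\text{ and }s_i\in\n .
\]
The sum lies in $\n^D$, so $x\in\n^j$. If $j<D$, then $a$ and $x$ have the same initial form. If $j=D$, then the initial form of $a$ lies in the ideal generated by the class of $x$ in degree $D$ and the classes of the $x_i$ in degree $D-1$.
\end{proof}

\section{Main result for graded rings}

We now turn to graded targets. For a standard graded algebra $A$, we call an ideal of $\widehat A=\prod_nA_n$ \emph{homogeneous} if it is extended from a homogeneous ideal of $A$.

We begin with the case in which $\m S$ is homogeneous. The expansion in standard monomials used below follows Meng \cite{Meng}. Theorem \ref{thm:factor} turns it into an inequality in each degree.

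\begin{proposition}\label{prop:homogeneous}
Let $A$ be standard graded over a field $K$. Let $(R,\m)\to S=\widehat A$ be a flat local extension such that $\m S$ is homogeneous. Put
\[
t=\depth S-\depth R,\qquad c=\edim S-\edim R-t .
\]
Then $t,c\ge0$ and $h_S\succeq(1+cz)\,h_R/(1-z)^t$.
\end{proposition}

\begin{proof}
Write $\m S=\q S$ with $\q\subseteq A$ homogeneous. The depth formula for flat extensions \cite[\S23]{Matsumura} gives $t=\depth A/\q$. By flatness, $\m^iS/\m^{i+1}S$ is free of rank $H_R(i)$ over $S/\m S$. Hence $\q^i/\q^{i+1}$ is a graded free $A/\q$-module of the same rank.

Let $f_1,\dots,f_r$ be minimal homogeneous generators of $\q$, of degrees $w_1,\dots,w_r$. They are independent, and $r=\edim R$. They give a presentation
\[
\bigoplus_{i\ge0}\q^i/A_+\q^i=K[X_1,\dots,X_r]/L .
\]
Fix a monomial order, and let $\Delta\subseteq\mathbb N^r$ be the set of exponents of the monomials outside the initial ideal of $L$. The set $\Delta$ is closed under decreasing coordinates. The elements $f^\alpha$ with $\alpha\in\Delta$ and $|\alpha|=i$ minimally generate $\q^i/\q^{i+1}$, so they form a basis of it. Therefore
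\[
h_R=\sum_{\alpha\in\Delta}z^{|\alpha|},\qquad
h_S=h_{A/\q}\sum_{\alpha\in\Delta}z^{w_1\alpha_1+\dots+w_r\alpha_r}.
\]

Define
\[
\Delta'=\bigl\{\beta\in\mathbb N^r:(\lfloor\beta_1/w_1\rfloor,\dots,\lfloor\beta_r/w_r\rfloor)\in\Delta\bigr\}.
\]
Theorem \ref{thm:factor} and division with remainder give
\begin{equation}\label{eq:exact}
h_S=\frac{G}{(1-z)^t}\,\prod_i[w_i]\sum_{\alpha\in\Delta}z^{w_1\alpha_1+\dots+w_r\alpha_r}
=\frac{G}{(1-z)^t}\sum_{\beta\in\Delta'}z^{|\beta|},
\end{equation}
where $G$ has nonnegative coefficients and $G(0)=1$. Since $\Delta$ is closed under decreasing coordinates, we have $\Delta\subseteq\Delta'$. So the last sum in \eqref{eq:exact} is $\succeq h_R$, and its linear coefficient is $r$. Comparing linear coefficients in \eqref{eq:exact} shows that $G=1+cz+\cdots$. The proposition follows.
\end{proof}

It remains to show that $\m S$ is homogeneous. The point is that a flat module over a complete local ring has many linear forms, and these convert derivations of $S$ into derivations of $R$.

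\begin{lemma}\label{lem:functional}
Let $(R,\m,k)$ be a complete local ring, and let $F$ be a flat $R$-module. Every $k$-linear map $\bar\pi\colon F/\m F\to k$ lifts to an $R$-linear map $\pi\colon F\to R$.
\end{lemma}

\begin{proof}
Let $I$ be the injective hull of $k$. By flatness, $F\otimes_Rk$ is a submodule of $F\otimes_RI$. Hence $\bar\pi$ extends to an element of
\[
\Hom_R(F\otimes_RI,I)=\Hom_R(F,\Hom_R(I,I))=\Hom_R(F,R).
\]
Restriction to the socle of $I$ shows that this element lifts $\bar\pi$.
\end{proof}

\begin{proposition}\label{prop:derivation}
Let $(R,\m)$ be a complete local ring such that every derivation of $R$ preserves $\m$. Let $S$ be a flat $R$-algebra. Then every derivation of $S$ preserves $\m S$. The same statement holds if, for both rings, we consider only derivations that are linear over a given subfield of $R$.
\end{proposition}

\begin{proof}
Let $E$ be a derivation of $S$. By the Leibniz rule it suffices to show that $E(x)\in\m S$ for $x\in\m$. If this fails for some $x$, Lemma \ref{lem:functional} gives an $R$-linear map $\pi\colon S\to R$ with $\pi(E(x))\notin\m$. Then $\pi\circ E|_R$ is a derivation of $R$ that does not preserve $\m$, a contradiction.
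\end{proof}

In characteristic zero, the hypothesis on $R$ can be arranged by Zariski's lemma \cite[Lemma 4]{Zariski}. It states the following. Let $(R,\m)$ be a complete local ring containing $\mathbb Q$, and let $\delta$ be a derivation such that $\delta(u)$ is a unit for some $u\in\m$. Then $R$ is the power series ring $R_1[[u]]$ over $R_1=\ker\delta\cong R/uR$. Induction on the dimension gives the next lemma.

\begin{lemma}\label{lem:zariski}
A complete local ring $R$ containing $\mathbb Q$ can be written as $R_0[[u_1,\dots,u_a]]$, where $(R_0,\m_0)$ is a complete local subring all of whose derivations preserve $\m_0$. If we consider only derivations that are linear over a subfield $k\subseteq R$, we can also arrange $k\subseteq R_0$.\qed
\end{lemma}

We can now prove our main result.

\begin{theorem}\label{thm:main}
Let $(R,\m)\to(S,\n)$ be a flat local extension. Suppose that $\widehat S\cong\widehat A$, where $A$ is standard graded over a field $K$. Assume one of the following:
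\begin{enumerate}[\rm(a)]
\item $K$ has characteristic zero;
\item $\gr_\m R$ has no nonzero derivation of degree $-1$;
\item the ideal $\m\widehat A$ is homogeneous.
\end{enumerate}
Put $t=\depth S-\depth R$ and $c=\edim S-\edim R-t$. Then $t,c\ge0$ and
\[
h_S\ \succeq\ \frac{1+cz}{(1-z)^t}\,h_R .
\]
In particular, $H_R(n)\le H_S(n)$ for all $n$.
\end{theorem}

\begin{proof}
We may assume that $R$ is complete and that $S=\widehat A$. Case (c) is Proposition \ref{prop:homogeneous}.

For $j\ge0$, let $D_j\colon S\to S$ act on $A_d$ as multiplication by $\binom dj$. The map $\sum_j\lambda^jD_j\colon S\to S[[\lambda]]$ multiplies $A_d$ by $(1+\lambda)^d$, so it is a ring homomorphism. Thus
\begin{equation}\label{eq:leibniz}
D_j(ab)=\sum_{i=0}^jD_i(a)D_{j-i}(b).
\end{equation}

An ideal $Q\subseteq S$ that is stable under all $D_j$ is homogeneous. Indeed, the matrix $\bigl(\binom dj\bigr)_{0\le d,j<m}$ is unitriangular. So for $d<m$, the projection onto $A_d$ agrees modulo $\n^m$ with an integer combination of the $D_j$. Hence each homogeneous component of an element of $Q$ lies in $\bigcap_m(Q+\n^m)=Q$. Since ideals of $S$ are closed, these components generate $Q$.

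\smallskip\noindent\emph{Case \textup{(a)}.}
Write $R=R_0[[u_1,\dots,u_a]]$ as in Lemma \ref{lem:zariski}. Then $S$ is flat over $R_0$. By Proposition \ref{prop:derivation}, the Euler derivation $D_1$ preserves $\m_0S$. In characteristic zero each $D_j=\binom{D_1}{j}$ is a polynomial in $D_1$, so $\m_0S$ is homogeneous.

Replacing $R$ by $R_0$ increases $t$ by $a$ and does not change $c$. Proposition \ref{prop:homogeneous} therefore gives $c\ge0$ and
\[
h_S\ \succeq\ \frac{1+cz}{(1-z)^{t+a}}\,h_{R_0}=\frac{1+cz}{(1-z)^t}\,h_R .
\]
Also $t=\depth S/\m S\ge0$.

\smallskip\noindent\emph{Case \textup{(b)}.}
Put $Q=\m S$ and $k=R/\m$. We prove by induction on $j$ that $D_j(Q)\subseteq Q$. This will reduce us to case (c).

Let $j\ge1$, and suppose that $D_i(Q)\subseteq Q$ for $i<j$. By \eqref{eq:leibniz}, these $D_i$ preserve every power of $Q$. For $a\in Q^m$ and $b\in Q^{m'}$ we therefore have
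\[
D_j(ab)\equiv aD_j(b)+bD_j(a)\pmod{Q^{m+m'}}.
\]
It follows that $D_j(Q^m)\subseteq Q^{m-1}$, and that $D_j$ induces a derivation $\partial$ of degree $-1$ on $\gr_QS$. By flatness,
\[
\gr_QS=\gr_\m R\otimes_kS/Q .
\]
For each $k$-linear map $\bar\pi\colon S/Q\to k$, the restriction of $(1\otimes\bar\pi)\circ\partial$ to $\gr_\m R$ is a derivation of degree $-1$. It is zero by hypothesis. Hence $\partial$ vanishes on $\gr_\m R$. It vanishes on $S/Q$ for degree reasons. Thus $\partial=0$, which gives $D_j(Q)\subseteq Q$.
\end{proof}

The argument in case (a) also produces a grading on $R$. We use the eigenspace decomposition of a derivation, a familiar device in the study of quasi-homogeneous singularities; compare \cite{SW}.

\begin{theorem}\label{thm:descent}
Let $k$ be an algebraically closed field of characteristic zero, and let $A$ be a finitely generated $\mathbb N^e$-graded $k$-algebra with $A_0=k$. Let $R$ be a complete local $k$-algebra with a flat local $k$-algebra map $R\to S=\widehat A$. Then
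\[
R\cong\widehat B[[u_1,\dots,u_a]],
\]
where $B$ is a finitely generated $\mathbb N^e$-graded $k$-algebra with $\dim_kB_\gamma\le\dim_kA_\gamma$ for all $\gamma$. If $A$ is a normal semigroup ring with its fine grading, then so is $B$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:zariski}, we may assume that every $k$-derivation of $R$ preserves $\m$. Choose an additive embedding $\iota\colon\mathbb Z^e\to k$. Let $E$ be the derivation of $S=\prod_\gamma A_\gamma$ that acts on $A_\gamma$ by $\iota(\gamma)$.

By Proposition \ref{prop:derivation}, $E$ preserves $\m S$. Modulo any power of $\n$, the projections onto the $A_\gamma$ are polynomials in $E$. As in the preceding proof, it follows that $\m S=\q S$ for an $\mathbb N^e$-graded ideal $\q\subseteq A$. Flatness gives an isomorphism
\[
\gr_\m R\cong\Phi:=\bigoplus_{i\ge0}\q^i/A_+\q^i .
\]
The algebra $\Phi$ is an $\mathbb N^e$-graded quotient of $\gr_\q A$, so $\dim_k\Phi_\gamma\le\dim_kA_\gamma$.

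By Lemma \ref{lem:functional}, choose an $R$-linear map $\pi\colon S\to R$ lifting $S/\m S\to S/\n=k$. Put $\delta=\pi\circ E|_R$. For $x\in\m$, write $E(x)=x'+\sum s_ix_i$ with $x',x_i\in\m$ and $s_i\in\n$. Then $\delta(x)\equiv x'\pmod{\m^2}$. Thus $\delta$ and $E$ induce the same map on $\m/\m^2$, and hence the same derivation of $\gr_\m R\cong\Phi$.

The generalized eigenspaces of a derivation of a finite-dimensional algebra form a grading. So $\delta$ defines compatible $\mathbb N^e$-gradings on the rings $R/\m^n$. For fixed $\gamma$ and $n\gg0$, we have $\dim_k(R/\m^n)_\gamma=\dim_k\Phi_\gamma$. Put
\[
B_\gamma=\varprojlim_n\,(R/\m^n)_\gamma,\qquad B=\bigoplus_\gamma B_\gamma .
\]
Choose homogeneous elements of $B$ that generate $\m$. The monomials of degree $\gamma$ in these elements span $(R/\m^n)_\gamma$ for all $n$, so they span $B_\gamma$. Hence $B$ is finitely generated, and $R=\prod_\gamma B_\gamma=\widehat B$.

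Suppose that $A$ is a normal semigroup ring. Then $S$ is a normal domain. By flat descent so is $R$, and hence so is $B$. All $B_\gamma$ have dimension at most one. Inverting the nonzero homogeneous elements of $B$ gives a Laurent polynomial ring over $k$, in which $B$ is spanned by monomials. Thus $B$ is a normal semigroup ring.
\end{proof}

\begin{remark}
\begin{enumerate}[(1)]
\item The factor $1+cz$ in Theorem \ref{thm:main} is sharp. Equality holds for $R$ standard graded and $S=R[y_1,\dots,y_c]/(y_1,\dots,y_c)^2$.

\item This factor cannot be kept for arbitrary targets. There are complete one-dimensional Cohen--Macaulay $k$-algebras $S$ with $H_S(2)<H_S(1)$ \cite{HW}. Such a ring is flat over $k[[x]]$, and the refined inequality would give $H_S(2)\ge H_S(1)$.

\item In characteristic $p$ the ideal $\m S$ need not be homogeneous, even when $R$ is Artinian. For $p\ge3$, the map $k[x]/(x^p)\to k[x,y]/(x^p,y^p)$ given by $x\mapsto x+y^2$ is flat, and the ideal $(x+y^2)$ is not homogeneous.
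\end{enumerate}
\end{remark}

The last example satisfies the inequality of Theorem A, but it shows that positive characteristic requires a different argument.

\begin{question}
Does Theorem A hold over fields of positive characteristic? Does it hold when $\widehat S$ is the completion of a positively graded algebra whose generators have different degrees?
\end{question}

\end{document}
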